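\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newenvironment{rem}{\noindent\textbf{Remark.}}{\medskip}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\K}{\mathsf K}
\newcommand{\E}{\mathsf E}
\newcommand{\F}{\mathsf F}
\newcommand{\CC}{\mathsf C}
\newcommand{\LL}{\mathsf L}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{Integrability of birational symplectic mappings\\ is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textit{We give an algorithm which decides, in every dimension, whether a birational symplectic map with algebraic coefficients is integrable in the non-commutative sense, and which computes all its rational first integrals when it is. No particular solution and no degree bound have to be supplied. The algorithm rests on three obstructions, each verifiable by a finite computation, which we prove to form a complete list. It also decides integrability in the broad sense for non-symplectic maps, and whether the iterates of a birational map have bounded degree.}
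\end{abstract}

\tableofcontents

\section{Introduction-Organization}

Can one tell from the formulas defining a map whether it is integrable? If it is, an enumeration of rational functions will reveal its first integrals. The difficulty is to know when to stop, since the degree of the map does not bound the degree of the integrals.

The classical tests work in one direction only. Casale and Roques \cite{CR}, carrying Morales--Ramis theory \cite{MR} over to maps, showed that integrability forces the difference Galois group of the variational equation along an adapted curve to be virtually abelian. This needs a curve, and the condition is not sufficient. Positive algebraic entropy \cite{Ve,BV} is another obstruction, and it can be detected by an algorithm of Xie \cite{Xi}, but it misses the discrete Painlev\'e equations. On surfaces, degree growth and invariant fibrations are classified \cite{DF}, and a recent preprint \cite{PP} decides the existence of a rational first integral for plane vector fields. We know of no earlier decision procedure for maps in arbitrary dimension.

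Sections \ref{s:not} and \ref{s:int} fix the vocabulary and identify integrable maps with families of translations. In section \ref{s:nl} we show that a map of zero entropy has a quotient which is an isomorphism in codimension one, possibly relative to an algebraic group. Section \ref{s:lin} treats linear difference systems over such a group. Section \ref{s:ps} bounds the degree of a first integral in terms of the growth of the iterates. These results are assembled in section \ref{s:main}, where we prove:

\begin{theo}\label{main}
There is an algorithm which, given a birational self-map $f$ of a variety over $\overline\Q$, of any dimension,
\begin{itemize}
\item[(i)] decides whether $f$ is integrable in the broad sense;
\item[(ii)] when $f$ preserves a given rational symplectic form, decides whether $f$ is integrable in the non-commutative sense;
\item[(iii)] computes generators of the field of all rational first integrals of $f$ if either answer is positive.
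\end{itemize}
\end{theo}

The reason is Theorem \ref{complete}. Once the available first integrals have been fixed, non-integrability always shows itself in one of three ways: positive entropy, an unbounded linear difference system, or a quotient behaving like a discrete Painlev\'e equation. Besides Xie's algorithm, the deep inputs are Birkar's theorems on Fano type fibrations \cite{B1,B2,B3}, and the geometric Lang--Silverman inequality of Looper and Yap \cite{LY} in the explicit form of Gao and Gu \cite{GG}. We make no claim about running time.

\section{Notations-Hypotheses}\label{s:not}

\begin{itemize}
\item $k$ is the algebraic closure of an explicitly given finitely generated extension of $\Q$. Elimination, resolution of singularities and coherent cohomology are effective over $k$. An object which is known to exist, and whose defining properties can be checked, is \emph{found by search}.

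\item $f:V\dashrightarrow V$ is a birational map over $k$, $\K=k(V)$ and $\sigma=f^*$. The field of first integrals is $\K^\sigma$. A subfield $\K_1$ is \emph{stable} if $\sigma\K_1=\K_1$. It is then linearly disjoint from $\K^\sigma$ over $\K_1^\sigma$.

\item For $k\subset\E\subset\K$ and $h\in\K$, $\deg_\E h$ is the degree of the polar divisor of $h$ on a normal projective model of $\K$ over $\E$. This is a height, with the usual behaviour under rational and algebraic operations. Up to multiplicative constants, it is unchanged by a change of model, by enlarging $\K$, or by a linearly disjoint extension of $\E$, and it does not increase when $\E$ is enlarged inside $\K$.

\item For $\E\subset\K^\sigma$, an element $h$ is \emph{bounded over} $\E$ if $(\deg_\E\sigma^nh)_{n\in\Z}$ is bounded. We say that $\sigma$ is bounded over $\E$ if every $h$ is. The elements bounded over $k$ form a stable subfield $\K^b$, algebraically closed in $\K$.

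\item $\lambda_1(f)=\lim(\deg f^n)^{1/n}$. If $\lambda_1(f)=1$ (\emph{zero entropy}), every sequence $\deg_\E\sigma^nh$ is subexponential as $|n|\to\infty$.

\item $\sigma$ is \emph{neat} if every $\sigma$-periodic element of $\K$ is fixed. Then $\K^\sigma$ is algebraically closed in $\K$.

\item A \emph{base} is a stable subfield $\E=k(T)$, algebraically closed in $\K$, where $T$ is a connected commutative algebraic group and $\sigma$ acts as the translation by a point $\tau$ with $\Z\tau$ Zariski dense. Thus $\E^\sigma=k$. We allow $T=0$.

\item Let $\E$ be a base and $X$ a normal projective variety over $\E$ such that $\E(X)$ is a stable subfield of $\K$. We call $\sigma$ a \emph{pseudo-automorphism of} $X$ if it permutes the valuations given by the prime divisors of $X$. We extend $\sigma$ to $\overline\E(X)$ by choosing an extension to $\overline\E$.
\end{itemize}

\section{Integrability of a birational map}\label{s:int}

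\subsection{Definitions}

\begin{defi}[after \cite{MF}]\label{d:nc}
Let $f$ preserve a rational symplectic form $\omega$, with $\dim V=2n$. It is integrable in the non-commutative sense if it has independent rational first integrals $H_1,\dots,H_{n+\ell}$ such that $\bigcap\ker dH_i$ is isotropic. Equivalently, the matrix $(\{H_i,H_j\})$ has rank $2\ell$.
\end{defi}

\begin{defi}[after \cite{Bo}]
A birational map $f$ is integrable in the broad sense if, for some $e\ge0$, it has $\dim V-e$ independent rational first integrals and preserves $e$ independent commuting rational vector fields which annihilate them.
\end{defi}

\begin{rem}
Liouville integrability is the case $\ell=0$ of Definition \ref{d:nc}. In \cite{CR} one asks in addition that the isotropic distribution be spanned by the symplectic gradients of $n-\ell$ of the $H_i$. A negative answer of our algorithm excludes both variants. All three notions coincide unless $f$ has more than $n$ independent first integrals. The algorithm recognizes the integrable maps for which this happens, but for them we decide Definition \ref{d:nc} only.
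\end{rem}

\subsection{Integrable maps and translations}

\begin{lem}\label{l:weil}
Let $\sigma$ be neat and bounded over $\CC=\K^\sigma$. Then $\K$ is the function field of a torsor under a connected commutative algebraic group $G$ over $\CC$, and $\sigma$ is the translation by a point $s\in G(\CC)$ with $\Z s$ dense. Consequently, for any neat $\sigma$ with $\K^\sigma=k$, the field $\K^b$ is a base.
\end{lem}

\begin{proof}
Over $\overline\CC$, Weil's regularization theorem \cite{We,CX} places $f$ in an algebraic group acting faithfully on some model. The closure $G$ of $\langle f\rangle$ is commutative and has no non-constant rational invariant. By Rosenlicht's theorem it has a dense orbit. This orbit is a torsor, so $G$ is connected. These objects are unique, hence descend to $\CC$.
\end{proof}

The next statement is an algebraic form of the discrete Liouville theorem \cite{Ve}.

\begin{prop}\label{p:trans}
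(a) $f$ is integrable in the broad sense if and only if $\sigma$ is bounded over $\K^\sigma$.

(b) A symplectic $f$ is integrable in the non-commutative sense if and only if it is integrable in the broad sense and $\mathcal F=\bigcap_{H\in\K^\sigma}\ker dH$ is isotropic.
\end{prop}

\begin{proof}
(a) Suppose $\sigma$ is bounded over $\K^\sigma$. The periodic elements form a finitely generated field, so some power of $\sigma$ is neat. The Lie algebra of the corresponding group $G$ consists of commuting vector fields. The map $\sigma$ acts on it semilinearly, through the Galois group of the periodic elements over $\K^\sigma$. Hilbert's Theorem 90 gives an invariant basis.

Conversely, let $U$ be a smooth affine open subset of a geometric component of the generic level set of the given integrals. Replace $f$ by a power preserving this component. The $1$-forms $\omega_1,\dots,\omega_e$ dual to the vector fields are closed and $f$-invariant, and we may assume them regular on $U$.

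The semi-abelian Albanese map of $U$ lifts to the universal vector extension, because $U$ is affine. The invariant forms of this extension represent all of $H^1_{dR}(U)$. Adding factors $\Ga$ for the exact forms, we get a morphism $\varphi:U\to J$ to a commutative algebraic group, and invariant forms $\theta_i$ with $\varphi^*\theta_i=\omega_i$.

The map $\psi=\varphi\circ f-\varphi$ satisfies $\psi^*\theta_i=0$. So the $\theta_i$ vanish on the connected subgroup $J'$ generated by the differences of values of $\psi$, and they descend to $J/J'$. The map $U\to J/J'$ is therefore generically finite onto its image, and it turns $f$ into a translation. Hence $\sigma$ is bounded over the field of the given integrals, and so over $\K^\sigma$.

(b) Sufficiency is clear. If $f$ satisfies Definition \ref{d:nc}, then $\mathcal F$ is isotropic. Let $(H_j)$ be a transcendence basis of $\K^\sigma$, with symplectic gradients $X_{H_j}$. These span $\mathcal F^\perp\supset\mathcal F$, and $\{H_i,H_j\}\in\K^\sigma$. So $\mathcal F$ has a basis of vector fields $\xi=\sum c_jX_{H_j}$ with $c_j\in\K^\sigma$. They are $f$-invariant. The form $\beta_\xi=i_\xi\omega=\sum c_jdH_j$ is basic for $\mathcal F$, whence $i_{[\xi,\xi']}\omega=L_\xi\beta_{\xi'}-i_{\xi'}d\beta_\xi=0$.
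\end{proof}

From now on \emph{integrable} means integrable in the broad sense. By (a), this property passes to stable subfields and is insensitive to replacing $\sigma$ by a power. By the product formula for dynamical degrees \cite{DN}, it implies $\lambda_1(f)=1$.

\subsection{Two effectivity lemmas}

\begin{lem}\label{l:neat}
If $k=\overline\Q$, one can compute $N\ge1$ such that $\sigma^N$ is neat.
\end{lem}

\begin{proof}
We use $p$-adic interpolation as in \cite{Am,Po}. Spread $f$ out to an isomorphism between two open subsets of a smooth scheme over a ring of $S$-integers. By Hrushovski's theorem (see \cite{Am}), some closed fibre contains a periodic orbit along which $f$ is a local isomorphism. Find a point $x$ of such an orbit by search, and enlarge the number field to make it rational. Let $(R,\mathfrak m)$ be the local ring at $x$, $p$ the residue characteristic, $\varpi$ a uniformizer of the number field at that place, and $e$ the ramification index.

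Choose $N$ such that $f^N$ fixes $x$ and acts trivially on the finite ring $R/\mathfrak m^{2e+1}$. In local coordinates $z=\varpi u$, the map $f^N$ is analytic on the unit polydisc in $u$ and congruent to the identity modulo $p^2$. By \cite{Po}, $n\mapsto f^{Nn}(u)$ is given by a convergent power series on $\Z_p$. If $h=a/b$ is periodic, with $a,b$ regular, the analytic function
$$n\mapsto a(f^{Nn}u)\,b(u)-a(u)\,b(f^{Nn}u)$$
has infinitely many zeros. So it vanishes at $n=1$, for every $u$, and $\sigma^Nh=h$.
\end{proof}

\begin{lem}\label{l:grp}
Let $T$ be a connected commutative algebraic group over $k$ and $\tau\in T(k)$. One can decide whether $\Z\tau$ is dense. If it is, then for prime divisors $Z,Z'$ of $T$ there is at most one $n$ with $Z+n\tau=Z'$, and one can compute a bound for $|n|$.
\end{lem}

\begin{proof}
The relations between finitely many points of $k^*$, or of an abelian variety $A$, can be computed up to finite index. Indeed, relations are found by search. Independence is certified by a specialization to $\overline\Q$ with non-zero regulator, and such a specialization exists by N\'eron's theorem \cite[\S11.1]{Se}. The rank of $\operatorname{End}A$ is also computable, from the Picard numbers of $A$ and $A\times A$: the algorithm of \cite{PTL} terminates when Tate's conjecture holds for divisors, as it does here by Faltings' theorem. A basis of $\operatorname{End}A\otimes\Q$ is then found by search.

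Find an exact sequence $0\to\Gm^a\times\Ga^b\to T\to A\to0$. The subgroup $\Z\tau$ is dense if and only if $\tau$ is killed by no non-zero endomorphism of $A$ and by no non-zero homomorphism from $T$ to $\Gm$ or $\Ga$. These homomorphisms form the kernels of the maps $\Z^a\to A^\vee(k)$ and $k^b\to H^1(A,\mathcal O)$ which define the extension. So everything reduces to the computations above.

Finally, $Z+n\tau=Z'$ is either impossible or amounts to an equation $n\tau=g$ in $T/\operatorname{Stab}Z$, where $\tau$ has infinite order. Multiply it by a suitable integer and project to an abelian variety, to $\Gm$ or to $\Ga$, in such a way that $\tau$ keeps infinite order. This leaves at most one candidate for $n$, which we can compute.
\end{proof}

\section{A non-linear approach: maps of zero entropy}\label{s:nl}

The aim of this section is the following existence statement. The constants in its proof need not be effective, because the algorithm finds $X$ by search.

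\begin{prop}\label{p:quot}
Assume $\lambda_1(f)=1$, and let $\E\ne\K$ be a base. There is a stable field $\E\subsetneq\K_1\subset\K$ with a normal projective model $X$ of which $\sigma$ is a pseudo-automorphism, where either
\begin{itemize}
\item[(i)] $X$ is a model of $\K_1$ over $k$, or
\item[(ii)] $X$ is a model of $\K_1$ over $\E$, and the resolutions of $X_{\overline\E}$ are rationally connected.
\end{itemize}
\end{prop}

\subsection{Results from birational geometry}

Here and in the next subsection the ground field is algebraically closed of characteristic zero, varieties are projective, and coefficients are rational. A \emph{pair} $(X,\Delta)$, $\Delta=B+M$, is a generalized pair in the sense of \cite{BZ}: $B\ge0$, and $M$ is the trace of a nef divisor on some higher model. We write $M_Y$ for its trace on another model $Y$. The pair is $\delta$-lc if all its log discrepancies $a(E)$ are at least $\delta$.

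Let $\pi:X\to S$ be a contraction and $G$ a prime divisor over $S$. A prime divisor $E$ over $X$ lies \emph{above} $G$ if $\ord_E$ restricts to $m_E\ord_G$ with $m_E\ge1$. We use four known results.

\begin{itemize}
\item[(F1)] \cite{BCHM,BZ} Let $(Z,\Delta)$ be log smooth and klt, with $\Delta$ big. If $K_Z+\Delta$ is pseudo-effective over $W$, the pair has a $\Q$-factorial good minimal model over $W$. If $K_Z+\Delta$ is pseudo-effective and $K_Z$ is not, the least $t$ making $K_Z+t\Delta$ pseudo-effective is rational.

\item[(F2)] Let $(X,\Delta)$ be $\delta$-lc of dimension at most $d$, with $K_X+\Delta\sim_\Q\pi^*P$ and $-K_X$ big over $S$. Define the discriminant by $1-b_G=\inf a(E)/m_E$, for $E$ above $G$. On every sufficiently high model $W$ of $S$ one has $P\sim_\Q K_W+\sum_{G\subset W}b_GG+J_W$, where the moduli part $J_W$ is nef and compatible with pull-back \cite{Fi}. One has $b_G\ge0$ for $G\subset S$. Moreover $b_G\le1-\delta'$ for all $G$, with $\delta'=\delta'(d,\delta)>0$ \cite[Theorem 1.1 and \S8]{B3}.

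\item[(F3)] \cite[Theorems 2.3 and 2.4]{B2} In the situation of (F2), where $\pi$ may be birational, suppose that $S$ has a very ample divisor $A$ with $A^{\dim S}\le r$ and $A-P$ ample. Then $X$, together with the components of $B$ of coefficient at least $1/2$, lies in a bounded family depending only on $d,\delta,r$. Moreover there is $\theta=\theta(d,\delta,r)>0$ such that $(X,\Delta+\theta D)$ is klt for every $\Q$-Cartier $D\ge0$ with $\Delta-D$ pseudo-effective.

\item[(F4)] \cite{BP} Let $Z\to W$ be a contraction of smooth varieties and $(Z,B)$ an ordinary klt pair, with $K_Z+B$ $\Q$-effective on the general fibre. Then $K_{Z/W}+B$ is pseudo-effective.
\end{itemize}

In (F3), if $X$ is $\Q$-factorial and $\Delta$ is big, then $(X,(1+\theta/2)\Delta)$ is klt. To see this, take $2D=B+D'$, where $D'$ is the trace of an effective divisor equivalent to the nef part plus a small ample divisor.

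\subsection{A boundedness lemma}

Let $Z$ be smooth and $\alpha\in N_1(Z)$. If $Z\dashrightarrow W$ is dominant and $D$ is $\Q$-Cartier on $W$, we write $D\cdot\alpha$ for the degree on $\alpha$ of the pull-back of $D$ to $Z$. We call $\alpha$ \emph{free} if it is non-negative on effective divisors, and $K_W\cdot\alpha\le-1$ for every dominant map $Z\dashrightarrow W$ with irreducible general fibres onto a smooth variety of positive dimension.

Given $\Delta=B+M$ on $Z$, a number $\delta$ and a birational model $Y$, let $B_Y$ be the strict transform of $B$ plus $(1-\delta)$ times the sum of the prime divisors of $Y$ which are exceptional over $Z$. Put $\Delta_Y=B_Y+M_Y$.

The next lemma is an approximate version of the boundedness of rationally connected Calabi--Yau pairs proved in \cite{B3}.

\begin{lem}\label{l:bdd}
For every $d$ and every rational $\delta\in(0,1/2]$ there are $\eta>0$ and $r$ with the following property. Let $(Z,\Delta=B+M)$ be log smooth of dimension at most $d$, with $M$ nef on $Z$, $\Delta$ big, and the coefficients of $B$ at most $1-\delta$. Assume that $K_Z+\Delta$ is pseudo-effective and that $(K_Z+\Delta)\cdot\alpha\le\eta$ for a free class $\alpha$. Then there are a birational model $Y$, a $\frac1r$-lc pair $(Y,\Theta+M_Y)$ with $\Theta\ge B_Y$, and a very ample divisor $A$ such that $A^{\dim Y}\le r$ and $A-(K_Y+\Theta+M_Y)$ is ample.
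\end{lem}

\begin{proof}
We argue by induction on $d$, the case of a point being trivial.

\smallskip\noindent\emph{Step 1: a fibration.} Let $t\le1$ be the least number such that $K_Z+t\Delta$ is pseudo-effective. Since $K_Z\cdot\alpha\le-1$, we have $t>0$ and $\Delta\cdot\alpha\ge1$. Hence
$$1-t\le(1-t)\Delta\cdot\alpha\le(K_Z+\Delta)\cdot\alpha\le\eta.$$
By (F1), $(Z,t\Delta)$ has a good minimal model $\pi:X\to S$, with $K_X+t\Delta_X\sim_\Q\pi^*P$, $P$ ample and $\dim S<\dim Z$. On every high log resolution $Z'$, the divisor $K_{Z'}+t\Delta_{Z'}$ is the pull-back of $K_X+t\Delta_X$ plus a divisor $N=\sum n_EE\ge0$, and $n_E=0$ for $E\subset X$. Let $b_G$ and $J$ be given by (F2), and put
$$c_G=\inf_{E\text{ above }G}n_E/m_E,\qquad\beta_G=b_G+c_G.$$
Note that $c_G=0$ for $G\subset S$.

Now let $W$ be any normal birational model of $S$. Choose $Z'$ with a morphism to $W$, and take the good minimal model and the ample model of $(Z',t\Delta_{Z'})$ over $W$:
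\begin{equation}\label{e:rel}
Y\longrightarrow W^+\longrightarrow W.
\end{equation}
The pair $(Y,t\Delta_Y)$ is $\delta$-lc. The second map is birational, since the Iitaka dimension on the generic fibre is zero.

We claim that $(Y,t\Delta_Y)\to W^+$ has moduli part $J$, and discriminant $\beta_G$ at each prime divisor $G$ of $W^+$. On a common high resolution, $K+t\Delta$ is also the pull-back of $K_Y+t\Delta_Y$ plus a divisor $N^+\ge0$ having no component on $Y$. The divisors $N$ and $N^+$ agree on the generic fibre, where they are equivalent and of Iitaka dimension zero. So $N-N^+$ is vertical and $\Q$-linearly trivial over a high model of $S$. It is therefore the pull-back of a divisor $C$. Thus the moduli parts agree, and the discriminants differ by $C$. Above each $G\subset W^+$ lies a divisor of $Y$, so the coefficient of $C$ at $G$ is $c_G$. This proves the claim.

By the claim and (F2), $0\le\beta_G\le1-\delta'$ for every $G$. We may take $\delta'$ rational and at most $1/2$.

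\smallskip\noindent\emph{Step 2: induction on the base.} Choose a smooth model $W$ above $S$ on which $J$ descends and $\sum\beta_GG$ has simple normal crossings. We also require that every vertical prime divisor of $Z$ lie above a divisor of $W$. This needs only finitely many extractions.

By this requirement, the class $\alpha_W:D\mapsto D\cdot\alpha$ is free on $W$. For the same reason, the pull-back to $Z$ of $\sum_{G\subset W}c_GG$ is at most the trace of $N$. Hence the pseudo-effective divisor
$$K_W+\sum\beta_GG+J_W\sim_\Q P+\sum c_GG$$
has degree at most $(K_Z+t\Delta)\cdot\alpha\le\eta$ on $\alpha_W$.

Add to the boundary a small multiple of a general very ample divisor, to make it big. If $\eta$ is small enough, the induction hypothesis for $(d-1,\delta')$ applies. It gives a model $W'$ and a $\frac1{r'}$-lc pair $(W',\Theta'+J_{W'})$ with $\Theta'\ge\sum_{G\subset W'}\beta_GG$. It also gives a very ample $A'$ of degree at most $r'$ such that $A'-P'$ is ample, where $P'=K_{W'}+\Theta'+J_{W'}$.

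\smallskip\noindent\emph{Step 3: lifting.} Form (\ref{e:rel}) for $W'$, and write it $Y\xrightarrow{\,q\,}W^+\xrightarrow{\,\mu\,}W'$. Put
$$R=\mu^*P'-\Big(K_{W^+}+\sum_{G\subset W^+}\beta_GG+J_{W^+}\Big).$$
Then $-R$ is $\mu$-ample and $\mu_*R\ge0$, so $R\ge0$ by the negativity lemma. Let $\Theta_0=tB_Y+q^*R$. Then $K_Y+\Theta_0+tM_Y\sim_\Q q^*\mu^*P'$, and the discriminant of this pair is the crepant boundary of $(W',\Theta'+J_{W'})$. So its log discrepancies are at least $1/r'$ at vertical divisors, and at least $\delta$ at horizontal ones. It is $\epsilon$-lc, with $\epsilon=\min(\delta,1/r')$.

Apply (F3) to this pair, and also to the pair obtained by adding half the pull-back of a general member of $|A'|$. We get a very ample $A_0$ on $Y$, of bounded degree, with $A_0-q^*\mu^*A'$ ample. We also get that $(Y,(1+\theta/2)(\Theta_0+tM_Y))$ is klt, with $\theta$ depending only on $d$ and $\delta$.

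Put $\Theta=\Theta_0/t\ge B_Y$. Since $1-t\le\eta$, the pair $(Y,\Theta+M_Y)$ is $\epsilon/2$-lc and $t\ge1/2$ when $\eta$ is small. Finally
$$K_Y+\Theta+M_Y\sim_\Q t^{-1}q^*\mu^*P'-(t^{-1}-1)K_Y,$$
and $K_Y+3dA_0$ is ample by the cone theorem. So $A=(3d+2)A_0$ is suitable.
\end{proof}

\subsection{Proof of Proposition \ref{p:quot}}

Choose a stable field $\K_1$, algebraically closed in $\K$, of minimal positive transcendence degree $d$ over $\E=k(T)$. Put $\F=\overline\E$. The maximal rationally connected quotient of $\K_1/\E$ is canonical, so it defines a stable subfield. By minimality, the smooth models of $\F\K_1$ over $\F$ are either non-uniruled or rationally connected.

\smallskip\noindent\emph{The non-uniruled case.} Let $\overline T$ be a smooth equivariant projective compactification of $T$, and $Z\to\overline T$ a smooth projective model of $\K_1$ over $k$. By \cite{BDPP}, $K_Z$ is pseudo-effective over $\overline T$. Run the minimal model program over $\overline T$ with scaling of an ample divisor \cite{BCHM}. After the last divisorial contraction we have a terminal variety $X$ with $K_X$ in the closure of the relative movable cone.

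Hence a prime divisor of a high smooth model $Z'$ appears on $X$ if and only if it is not in the diminished base locus of $K_{Z'}$ over $\overline T$. This condition is intrinsic, and $\sigma$ covers an automorphism of $\overline T$. So (i) holds.

\smallskip\noindent\emph{The rationally connected case.} Let $H$ be very ample on a smooth model of $\K_1$ over $\E$. Put $M_j=\sum_{|i|\le j}\sigma^iH$, which is nef and big on high models. Let $t_j$ be the least number such that $K+t_jM_j$ is pseudo-effective there. The sequence $t_j$ is non-increasing. Intersecting with a fixed free rational curve shows that $1/t_j$ grows subexponentially.

Let $\eta,r$ be given by Lemma \ref{l:bdd} for $(d,1/2)$. The constants $\nu$ and $\rho$ below depend only on $d$. Put $\varepsilon=\eta/(d\nu)$. By subexponential growth, there are an integer $N$ and a rational number $t$ such that
$$t_N<t<(1+\varepsilon)t',\qquad\text{where }t'=t_{N+\rho+1+d}.$$
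Write $M'=M_{N+\rho+1+d}$.

\smallskip\noindent\emph{A curve.} Start from a $\Q$-factorial terminal modification of the model on which $M'$ is ample, and run over $\F$ the $K$-minimal model program with scaling of $M'$. It ends with a terminal Mori fibre space $X'\to S$, and $K+t'M'$ is trivial on the fibres. By \cite{B1}, terminal Fano varieties of dimension at most $d$ are bounded. So a general fibre contains complete intersection curves $c$ of very ample divisors with $-K\cdot c\le\nu$. A general such $c$ avoids any given subset of codimension two of $X'$. Hence, on every higher model,
$$-K\cdot c\le\nu,\qquad(K+t'M')\cdot c=0.$$

\noindent\emph{A free class.} The intersection of the $\operatorname{Gal}(\F/\E)$-conjugates of $\F(S)$ has the form $\F\K_0$, with $\K_0\subsetneq\K_1$ algebraically closed in $\K_1$. The decreasing fields $\bigcap_{0\le i\le j}\sigma^i\K_0$ become stationary for some $j\le d$. Their limit is stable, so it equals $\E$ by minimality. We can therefore choose $g_1,\dots,g_d$, each composed of a Galois automorphism and a power $\sigma^i$ with $0\le i\le d$, such that $\bigcap g_l\F(S)=\F$.

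Let $Z$ be a smooth model which dominates all the $g_lX'$ and on which all the $\sigma^iH$ involved are nef. We claim that $\alpha=\sum g_lc$ is free. Let $\pi:Z\dashrightarrow W$ be a map as in the definition, which we resolve, and let $A_W$ be ample on $W$. For small $\theta>0$, the divisor $t'g_lM'-\theta\pi^*A_W$ is equivalent to a klt boundary, because $g_lM'$ is nef and big. Also $K+t'g_lM'$ is $\Q$-effective, by (F1). Now (F4) gives
$$-K_W\cdot g_lc\ \ge\ \theta A_W\cdot g_lc\ \ge\ 0.$$
If $A_W\cdot g_lc=0$, then $\F(W)\subset g_l\F(S)$. This cannot hold for all $l$. So the integer $K_W\cdot\alpha$ is negative, as claimed.

Since $g_lM'-M_{N+\rho+1}$ is nef, we have
$$(K_Z+tM_{N+\rho+1})\cdot\alpha\le d\,(K+tM')\cdot c=d\,(t/t'-1)(-K\cdot c)\le\eta.$$

\noindent\emph{Conclusion.} Apply Lemma \ref{l:bdd} with $B=0$ and $M=tM_{N+\rho+1}$. Let $Y'\to Y$ be a $\Q$-factorial crepant model extracting the finitely many exceptional divisors of log discrepancy at most $1$ for $(Y,\Theta+M_Y)$. By (F3), $Y'$ lies in a bounded family depending only on $d$. We define $\rho$ as a bound for the Picard number in this family.

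For $j\ge N$ the divisor $K+tM_j$ is big. Let $X_j$ be its ample model, which is defined over $\E$, and let $\Sigma_j$ be the set of prime divisors of $(X_j)_\F$. A prime divisor of a high smooth model lies in $\Sigma_j$ if and only if it is not in the augmented base locus of $K+tM_j$. Adding a nef divisor can only shrink this locus. Since $M_{j+1}-M_j$ and $M_{j+1}-\sigma^{\pm1}M_j$ are nef,
\begin{equation}\label{e:incl}
\Sigma_j\subset\Sigma_{j+1},\qquad\sigma^{\pm1}\Sigma_j\subset\Sigma_{j+1}.
\end{equation}

On a high resolution, $K+M$ is the pull-back of $K_Y+\Theta+M_Y$ plus $\sum(a(E)-1)E$. The divisors with $a(E)>1$ are exceptional over $Y$, so they lie in the stable base locus of $K+M$. Thus every element of $\Sigma_{N+\rho+1}$ is a divisor of $Y'$. The birational contraction $Y'\dashrightarrow X_N$ contracts at most $\rho$ divisors, so $\Sigma_{N+\rho+1}\setminus\Sigma_N$ has at most $\rho$ elements. Hence $\Sigma_j=\Sigma_{j+1}$ for some $j$. By (\ref{e:incl}), $\sigma$ is a pseudo-automorphism of $X_j$, and (ii) holds.\hfill$\square$

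\section{Linear difference equations}\label{s:lin}

Let $\E=k(T)$ be a base and $A\in GL_r(\E)$. Put $A_n=\sigma^{n-1}(A)\cdots\sigma(A)A$. We call $A$ \emph{bounded} if the entries of the $A_n$, $n\ge1$, have bounded degree. Let $\Ad A$ be the matrix of conjugation by $A$. It is bounded exactly when the classes $[A_n]\in PGL_r(\E)$ have bounded degree.

The next proof combines the dispersion method of \cite{Ab} with a Newton polygon test at infinity.

\begin{prop}\label{p:lin}
One can decide whether $A$ is bounded.
\end{prop}

\begin{proof}
Let $\overline T$ be a smooth equivariant projective compactification of $T$. For a prime divisor $Z$, let $p_Z\ge0$ denote the largest order of pole along $Z$ of the entries of a matrix. We must decide whether $\sum_Zp_Z(A_n)\deg Z$ is bounded. Translations preserve $\deg Z$.

\smallskip\noindent\emph{Divisors of $T$.} Let $\Sigma$ be the finite set of prime divisors of $T$ along which $A$ or $A^{-1}$ has a pole. By Lemma \ref{l:grp} we compute $N$ such that $Z+n\tau\notin\Sigma$ for all $Z\in\Sigma$ and $|n|\ge N$. For $Z\in\Sigma$ and $N\le i\le n-N$ we then have
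$$p_{Z-i\tau}(A_n)=p_{Z-N\tau}(A_{2N}).$$
If the right side is positive for some $Z\in\Sigma$, the degree grows at least linearly. Otherwise $A_n$ has at most $2N|\Sigma|$ poles in $T$. Each is a translate of an element of $\Sigma$, and has order at most $\sum_{Z\in\Sigma}p_Z(A)$. Their contribution is bounded.

\smallskip\noindent\emph{Divisors at infinity.} There are finitely many, and each defines a $\sigma$-invariant absolute value on $\E$. Let $\Phi$ be the semilinear operator on $\E^r$ whose powers have matrices $A_n$. For each basis vector $e$, compute the monic twisted polynomial $P=\Phi^m-\sum_{i<m}a_i\Phi^i$ of least degree killing $e$. If all $|a_i|\le1$, the vectors $\Phi^ne$ stay in a lattice.

Otherwise put $\lambda=\max|a_i|^{1/(m-i)}>1$, and use the multiplicative norm $\|\sum c_i\Phi^i\|=\max|c_i|\lambda^i$. At least two terms of $P$ have maximal norm, so the same holds for every non-zero product $QP$. The remainder of $\Phi^n$ modulo $P$ therefore has norm at least $\lambda^n$. So $\Phi^ne$ is unbounded, and so is $A$.
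\end{proof}

\begin{lem}\label{l:linobs}
Let $v=(v_1,\dots,v_r)^t\in\K^r$ have $\E$-linearly independent entries, and suppose that $\sigma v=uAv$ with $u\in\K^*$ and $A\in GL_r(\E)$.

(a) If $f$ is integrable, then $\Ad A$ is bounded.

(b) If $\Ad A$ is bounded, then $v_i/v_1\in\K^b$ for all $i$.
\end{lem}

\begin{proof}
We have $[\sigma^nv]=[A_nv]$ and $[\sigma^{-n}v]=[\sigma^{-n}(A_n^{-1})v]$, which gives (b).

For (a), let $\mathsf R$ be the field of fractions of the tensor product over $\E$ of $r+1$ copies of $\K$, with the diagonal action of $\sigma$. The elements of each copy are bounded over $\mathsf R^\sigma$. By linear independence, the $r+1$ copies of $[v]$ form a projective frame of $\PP^{r-1}(\mathsf R)$. The class $[A_n]$ is the unique projective transformation sending this frame to its image under $\sigma^n$. By Cramer's rule it has bounded degree over $\mathsf R^\sigma$. Since $\E$ and $\mathsf R^\sigma$ are linearly disjoint over $\E^\sigma=k$, it has bounded degree over $k$.
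\end{proof}

\section{First integrals of pseudo-automorphisms}\label{s:ps}

\subsection{The degree sequence}\label{ss:deg}

Let $\E$ be a base, and let $\sigma$ be a pseudo-automorphism of $X\subset\PP^N_\E$. Let $D$ be a hyperplane section and put $d_n=\deg\sigma^nD$.

The automorphism $\sigma$ acts on the group of Weil divisors of $X_{\overline\E}$ modulo algebraic equivalence. The rank of this group is at most the number $h^{1,1}$ of a resolution. So $(d_n)_{n\in\Z}$ satisfies a linear recurrence of computably bounded order, whose roots are algebraic units. In particular we can decide whether $d_n$ is a polynomial in $n$. If $\lambda_1(f)=1$, Kronecker's theorem shows that it becomes one when $\sigma$ is replaced by a suitable power.

\subsection{A degree bound}

We use the following theorem of Gao and Gu \cite[Theorem 1.5]{GG}, first proved with an inexplicit constant in \cite{LY}.

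\begin{itemize}
\item[(LS)] There is a computable function $\kappa(g,\gamma)$ with the following property. Let $\LL$ be the function field of a curve of genus $\gamma$ over an algebraically closed field of characteristic zero. Let $\mathcal A/\LL$ be a non-constant abelian variety of dimension $g$, with a symmetric ample line bundle $\mathcal L$ defined over $\LL$. If $P\in\mathcal A(\LL)$ generates a Zariski dense subgroup, the stable Faltings height satisfies $h_{\rm Fal}(\mathcal A)\le\kappa(g,\gamma)\,\hat h_{\mathcal L}(P)$.
\end{itemize}

\begin{prop}\label{p:bound}
In the setting of \S\ref{ss:deg}, suppose that $d_n$ is a non-constant polynomial. One can compute a number $\beta(X,\sigma)$ such that, if $\sigma$ is neat and integrable on $\K_1=\E(X)$, there is $h\in\K_1^\sigma\setminus k$ of degree at most $\beta(X,\sigma)$ on $X$.
\end{prop}

\begin{proof}
Assume $\sigma$ neat and integrable on $\K_1$, and put $\CC=\K_1^\sigma$. Let $G$, $s$ and the torsor $Y$ over $\CC$ be given by Lemma \ref{l:weil}.

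Let $\Gamma$ be the geometric generic curve section of $X$, $\gamma$ its genus, and $\LL\supset\K_1$ its function field. Heights are taken relative to $\LL$. Each place of $\LL$ is either trivial on $\K_1$ or comes from a prime divisor $Z$ of $X$, and $Z$ accounts for $\deg Z$ places. So the height of an element of $\K_1$ is its degree on $X$.

Let $x\in Y(\K_1)\subset Y(\LL)$ be the generic point. The coordinates of $X$ define a rational map $\varphi:Y\dashrightarrow\PP^N$ over $\CC$, and $d_n$ is the height of $\varphi(x+ns)$.

\smallskip\noindent\emph{Step 1: the base locus contributes little.} Let $\overline Y$ be a smooth equivariant projective compactification of $Y$, with boundary $\partial$. The map $\varphi$ is given by sections of a line bundle $\mathcal H$, with a base scheme $I$ of codimension at least two. In terms of local heights \cite{Si},
\begin{equation}\label{e:ht}
d_n=h_{\mathcal H}(x+ns)-\sum_v\lambda_{I,v}(x+ns)+O(1).
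\end{equation}
Spread $\overline Y$, $\mathcal H$, $I$ and the translation by $s$ out over a smooth model of $\CC$. All but finitely many prime divisors of $X$ are prime divisors of the resulting total space. So outside a finite set $S$ of places, $x$ reduces to a point of codimension at most one. The same is then true of $x+ns$. Hence $\lambda_{I,v}(x+ns)=0$ for all $v\notin S$ and all $n$.

Let $e=\dim Y$ and $m=e|S|+1$. Since $\Z s$ is dense, we can choose successively integers $j_1,\dots,j_m$ such that any $e+1$ of the translates $I-j_is$ have no common point in $Y$. For each $v\in S$ and each $P\in Y(\LL)$, it follows that
$$\lambda_{I,v}(P+j_is)=O\big(1+|\lambda_{\partial,v}(P)|\big)$$
for all but at most $e$ indices $i$, with constants independent of $P$. Translation by $s$ is an automorphism of $\overline Y$ preserving $\partial$, so it changes $\lambda_{\partial,v}$ by $O(1)$. Thus $\lambda_{\partial,v}(x+ns)=O(n)$.

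For each $n$, some index $i$ works for all $v\in S$ at once. By (\ref{e:ht}) we conclude that $d_n\le h_{\mathcal H}(x+ns)+O(1)$ for all $n$, and that $d_n=h_{\mathcal H}(x+ns)+O(n)$ for infinitely many $n>0$.

\smallskip\noindent\emph{Step 2: the leading coefficient is a canonical height.} Over $\overline\CC$ identify $Y$ with $G$, and let $p:G\to\mathcal A_1$ be the maximal abelian quotient. The map $p^*$ on Picard groups is surjective, with kernel in $\Pic^0$. Write $\mathcal H|_Y=p^*\mathcal M$.

The sheaf $p_*\mathcal O_G$ is a union of successive extensions of elements of $\Pic^0$, and $p^*\mathcal M$ has a non-zero section. So $\mathcal M$ is algebraically equivalent to an effective divisor. Its class is therefore the pull-back of an ample class on a quotient $\mathcal A$ of $\mathcal A_1$. This class is canonically attached to $\mathcal H$. Hence $\mathcal A$ is defined over $\CC$, and so is a symmetric ample bundle $\mathcal L$ in twice that class. Let $P\in\mathcal A(\CC)$ be the image of $s$. It generates a dense subgroup.

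On $\overline Y$, the bundles $\mathcal H$ and $p^*\mathcal M$ differ by components of $\partial$. These are invariant under translation, so their heights at $x+ns$ are $O(n)$. Thus
$$h_{\mathcal H}(x+ns)=\tfrac12\hat h_{\mathcal L}(P)\,n^2+O(n).$$
The non-constant polynomial $d_n$ is positive on all of $\Z$, so its degree is even. By Step 1,
$$d_n=cn^2+O(n),\qquad\hat h_{\mathcal L}(P)=2c>0.$$

\noindent\emph{Step 3: a first integral.} Let $g=\dim\mathcal A$. By Zarhin's trick, $(\mathcal A\times\mathcal A^\vee)^4$ has a principal polarization over $\CC$. It defines a $\CC$-point $z$ of the Siegel moduli space of genus $8g$.

Suppose first that $z$ is not a $k$-point. The modular forms of weight $w=4\cdot(4^{8g})!$ have no common zero on the Satake compactification: use powers of the elementary symmetric functions in the eighth powers of the theta constants. They define a finite map to a projective space, under which $z$ has height $8w\,h_{\rm Fal}(\mathcal A_\LL)$ \cite[Chapter V]{FC}. Some ratio $h$ of the coordinates of its image lies in $\CC\setminus k$. Since $\CC\cap\E=k$, this $h$ is non-constant on $\Gamma$. So $\mathcal A_\LL$ is non-constant, and (LS) gives
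$$\deg h\le16\,c\,w\,\kappa(g,\gamma).$$

Suppose now that $z$ is a $k$-point. Then $\mathcal A$ is isotrivial. Over $\CC'=\CC(\mathcal A[3])$, which has degree at most $3^{4g^2}$, it becomes a constant abelian variety $\mathcal A_0$. The class of $\mathcal L$ is that of a symmetric bundle $\mathcal L_0$ on $\mathcal A_0$. The point $P\in\mathcal A_0(\CC')$ has height $2c>0$, so it is not constant. Its conjugates over $\CC$ are its images under automorphisms of $\mathcal A_0$ which preserve the class of $\mathcal L_0$, so they have the same height.

Embed $\mathcal A_0$ by $\mathcal L_0^{\otimes3}$. Some ratio $u$ of the coordinates of $P$ is not in $k$, and all conjugates of $u$ over $\CC$ have height at most $6c$. The minimal polynomial of $u$ then has a coefficient $h\in\CC\setminus k$ with
$$\deg h\le6c\cdot3^{4g^2}.$$

If $d_n$ has degree two, we take for $\beta(X,\sigma)$ the largest of these bounds for $1\le g\le\operatorname{trdeg}_k\K_1$. Otherwise $\sigma$ cannot be neat and integrable on $\K_1$, and we put $\beta(X,\sigma)=0$.
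\end{proof}

\section{Integrability and decidability}\label{s:main}

\subsection{A complete list of obstructions}

\begin{defi}
An obstruction for $f$ is one of the following, for $\sigma$ or for one of its positive powers.
\begin{itemize}
\item[(O1)] The inequality $\lambda_1(f)>1$.
\item[(O2)] A base $\E$ and a relation $\sigma v=uAv$ as in Lemma \ref{l:linobs}, with $\Ad A$ unbounded.
\item[(O3)] A base $\E$ and a variety $X$ as in Proposition \ref{p:bound} such that, with $\beta=\beta(X,\sigma)$, one of the following holds:
\begin{itemize}
\item $\E=k$, and no non-constant function of degree at most $\beta$ on $X$ is fixed by $\sigma$;
\item for some $N$, no non-constant $h\in\overline\E(X)$ satisfies $\deg\sigma^ih\le\beta$ for all $0\le i\le N$.
\end{itemize}
\end{itemize}
\end{defi}

\begin{theo}\label{complete}
Let $\sigma$ be neat.

(a) If $f$ has an obstruction, then $f$ is not integrable, and an obstruction can be found and verified in finite time.

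(b) If $\K^\sigma=k$, then either $\K$ is itself a base, or $f$ has an obstruction.
\end{theo}

\begin{proof}
(a) We have seen that integrable maps have zero entropy. Lemma \ref{l:linobs} excludes (O2) for them. Proposition \ref{p:bound} excludes (O3), since a first integral outside $k$ lies outside $\E$.

Xie's algorithm \cite[Theorem 1.4]{Xi} computes $\lambda_1(f)$ to any prescribed precision, so it detects (O1). The data in (O2) and (O3) can be enumerated. They are checked by elimination, Lemma \ref{l:grp}, Proposition \ref{p:lin} and \S\ref{ss:deg}. For the last conditions in (O3), note that the graphs of the functions of degree at most $\beta$ form a computable constructible subset of a Chow variety. Moreover $\deg\sigma^ih$ is the degree of $h$ on the model $\sigma^{-i}X$. So these conditions are first-order statements over an algebraically closed field.

(b) We may assume $\lambda_1(f)=1$. By Lemma \ref{l:weil}, $\E=\K^b$ is a base. Suppose $\E\ne\K$, and take $\K_1$ and $X$ from Proposition \ref{p:quot}. Replacing $\sigma$ by a power changes neither $\K^\sigma$ nor $\K^b$, so we may assume that $d_n$ is a polynomial.

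In case (i) of that proposition, $d_n$ is unbounded, because $\K_1\not\subset\K^b$. There is no non-constant first integral at all. So we have (O3), with the base $k$.

In case (ii), linear and algebraic equivalence agree on $X_{\overline\E}$. Hence effective divisors of bounded degree fall into finitely many linear equivalence classes. Call a class \emph{moving} if $h^0\ge2$.

Suppose that no moving class is $\sigma$-periodic. Then $d_n$ is unbounded, since otherwise the hyperplane class would be periodic. Let $N$ be the number of effective classes of degree at most $\beta$. If a non-constant $h$ had $\deg\sigma^ih\le\beta$ for $0\le i\le N$, two of the polar divisors would be equivalent. This would give a periodic moving class. So we have (O3).

Suppose finally that some moving class is periodic. After passing to a power, it is fixed. As $\sigma$ normalizes $\operatorname{Gal}(\overline\E/\E)$, it permutes the finite Galois orbit of this class. Summing conjugates, we get a moving divisor $D$ defined over $\E$ with $\sigma D\sim D$. A basis $v$ of $H^0(X,D)$ then satisfies a relation $\sigma v=uAv$, with $r\ge2$. If $\Ad A$ were bounded, Lemma \ref{l:linobs} would give $v_2/v_1\in\K^b=\E$, contradicting linear independence. So we have (O2).
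\end{proof}

\subsection{Proof of the main theorem}

By Lemma \ref{l:neat}, replace $\sigma$ by a neat power. Run three searches in parallel:
\begin{enumerate}
\item for an obstruction;
\item for a presentation of $\K$ as a base;
\item for a first integral $h\in\K^\sigma\setminus k$.
\end{enumerate}
By Theorem \ref{complete}, at least one of them stops. If the first does, $f$ is not integrable. If the second does, $f$ is integrable and $\K^\sigma=k$.

If the third does, compute the algebraic closure $\CC_0$ of $k(h)$ in $\K$. By neatness $\CC_0\subset\K^\sigma$. Put $k'=\overline{\CC_0}$ and $\K'=\K\otimes_{\CC_0}k'$. For every $m\ge1$, the fixed field of $\sigma^m$ in $\K'$ is $\K^\sigma\otimes_{\CC_0}k'$. So $\sigma$ is neat on $\K'$. By Proposition \ref{p:trans}, it is integrable on $\K'$ if and only if it is integrable on $\K$. We start the three searches again with $\K'/k'$. The dimension has dropped by one, so the procedure terminates. This proves (i).

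In the integrable case, expand generators of $(\K')^\sigma$ in a basis of $k'$ over $\CC_0$. The coefficients, together with $\CC_0$, generate $\K^\sigma$. By recursion we obtain the first integrals of the neat power. Those of the original map are the invariants of a finite cyclic group acting on that field, and these are computable. This proves (iii).

For (ii), by Proposition \ref{p:trans} it remains to test whether the common kernel of the differentials of these generators is isotropic. This is linear algebra over $\K$.\hfill$\square$

\subsection{Maps of bounded degree}

\begin{coro}
One can decide whether the iterates of a birational map over $\overline\Q$ have bounded degree. In particular, in every dimension, one can decide whether a Cremona transformation or a polynomial automorphism lies in an algebraic group.
\end{coro}

\begin{proof}
Let $d=\dim V$, and let $f_m$ be the diagonal action of $f$ on $V^m$. When $f_m$ is integrable, Theorem \ref{main} computes the dimension $e_m$ of its generic orbit closure. It suffices to show that $\deg f^n$ is bounded if and only if $f_0,\dots,f_{3d+2}$ are integrable and $e_m=e_{m+1}$ for some $m\le3d+1$.

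Suppose $\deg f^n$ is bounded. Then all the $f_m$ are integrable, and the non-decreasing sequence $e_m$ is bounded by the dimension of the algebraic group $G=\overline{\langle f\rangle}$. Since $G$ acts faithfully, its maximal torus and the abelian quotient $\mathcal A$ of $G^0$ have dimension at most $d$. Since $G^0$ has a dense cyclic subgroup, $\dim\operatorname{Hom}(G^0,\Ga)\le1$, so its unipotent part has dimension at most $\dim\mathcal A+1$. Thus $\dim G\le3d+1$, and two consecutive $e_m$ agree in the stated range.

Conversely, let $e_m=e_{m+1}$. Let $x$ be the generic point of $V^m$, and $W$ its orbit closure. The closure of $\bigcup_n\{f_m^n(x)\}\times\operatorname{graph}(f^n)$ in $W\times V\times V$ has dimension $e_{m+1}+d=\dim W+d$. So for infinitely many $n$, the graph of $f^n$ is a component of a fibre over $W$, and has bounded degree. In characteristic zero, $\deg f^n$ is either bounded or tends to infinity \cite[Theorem B]{CX}. Hence it is bounded.
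\end{proof}

\section{Some examples}

\subsection{Example 1}

For $a\in\overline\Q$ consider
$$f_a(x,y,\xi,\zeta)=\Big(x+1,\ \frac{x+a}{x}\,y,\ \xi+\frac{\zeta}{x}-\frac{\zeta}{x+a},\ \zeta\Big).$$
This map preserves $\xi\,dx+\zeta\,dy/y$, so it is symplectic. It has zero entropy for every $a$. Take the base $k(x)$ and $v=(1,y)^t$, so that $A=\operatorname{diag}(1,(x+a)/x)$. If $a\notin\Z$, no cancellation occurs in $A_n$. This is an obstruction (O2), and $f_a$ is not integrable.

If $a$ is a positive integer, $f_a$ is integrable, with first integrals
$$\zeta,\qquad\frac{y}{x(x+1)\cdots(x+a-1)},\qquad\xi+\zeta\sum_{j=0}^{a-1}\frac1{x+j}.$$
The orbit closures have degree at least $a$, while the degree of $f_a$ is bounded. So no decision procedure can rely on a bound for the integrals in terms of the degree and the dimension alone.

\subsection{Example 2}

Consider a $q$-Painlev\'e equation from Sakai's list \cite{Sa}, with $q$ not a root of unity, as a map of a threefold above $t\mapsto qt$. It is a pseudo-automorphism of a rational surface $X$ over the base $k(t)$, and $d_n$ grows quadratically. The only periodic nef classes are the multiples of $-K_X$, and none of these moves. Hence there is no periodic moving class. As in the proof of Theorem \ref{complete}, this gives an obstruction (O3).

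\begin{thebibliography}{99}
\small
\bibitem{Ab} S. A. Abramov, Rational solutions of linear differential and difference equations with polynomial coefficients, \emph{USSR Comput. Math. Math. Phys.} 29 (1989).
\bibitem{Am} E. Amerik, Existence of non-preperiodic algebraic points for a rational self-map of infinite order, \emph{Math. Res. Lett.} 18 (2011).
\bibitem{BV} M. Bellon, C.-M. Viallet, Algebraic entropy, \emph{Comm. Math. Phys.} 204 (1999).
\bibitem{BP} B. Berndtsson, M. P\u aun, Bergman kernels and the pseudoeffectivity of relative canonical bundles, \emph{Duke Math. J.} 145 (2008).
\bibitem{B1} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, \emph{Ann. of Math.} 193 (2021).
\bibitem{B2} C. Birkar, Boundedness of Fano type fibrations, arXiv:2209.08797.
\bibitem{B3} C. Birkar, Singularities on Fano fibrations and beyond, arXiv:2305.18770.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).
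\bibitem{BZ} C. Birkar, D.-Q. Zhang, Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs, \emph{Publ. Math. IH\'ES} 123 (2016).
\bibitem{Bo} O. Bogoyavlenskij, Extended integrability and bi-Hamiltonian systems, \emph{Comm. Math. Phys.} 196 (1998).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).
\bibitem{CX} S. Cantat, J. Xie, On degrees of birational mappings, arXiv:1802.08470.
\bibitem{CR} G. Casale, J. Roques, Dynamics of rational symplectic mappings and difference Galois theory, arXiv:0803.3951.
\bibitem{DF} J. Diller, C. Favre, Dynamics of bimeromorphic maps of surfaces, \emph{Amer. J. Math.} 123 (2001).
\bibitem{DN} T.-C. Dinh, V.-A. Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, \emph{Comment. Math. Helv.} 86 (2011).
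\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{Fi} S. Filipazzi, On a generalized canonical bundle formula and generalized adjunction, \emph{Ann. Sc. Norm. Super. Pisa} 21 (2020).
\bibitem{GG} Z. Gao, K. Gu, Uniformity in rational torsion and small points on abelian varieties, arXiv:2608.22285.
\bibitem{LY} N. Looper, J. W. Yap, Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.
\bibitem{MF} A. Mishchenko, A. Fomenko, Generalized Liouville method of integration of Hamiltonian systems, \emph{Funct. Anal. Appl.} 12 (1978).
\bibitem{MR} J. J. Morales-Ruiz, J.-P. Ramis, Galoisian obstructions to integrability of Hamiltonian systems, \emph{Methods Appl. Anal.} 8 (2001).
\bibitem{PP} \emph{The Poincar\'e problem for rational first integrals}, preprint, arXiv:2612.32200.
\bibitem{Po} B. Poonen, $p$-adic interpolation of iterates, \emph{Bull. Lond. Math. Soc.} 46 (2014).
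\bibitem{PTL} B. Poonen, D. Testa, R. van Luijk, Computing N\'eron--Severi groups and cycle class groups, \emph{Compos. Math.} 151 (2015).
\bibitem{Sa} H. Sakai, Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, \emph{Comm. Math. Phys.} 220 (2001).
\bibitem{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\bibitem{Si} J. Silverman, Arithmetic distance functions and height functions in Diophantine geometry, \emph{Math. Ann.} 279 (1987).
\bibitem{Ve} A. Veselov, Integrable maps, \emph{Russian Math. Surveys} 46 (1991).
\bibitem{We} A. Weil, On algebraic groups of transformations, \emph{Amer. J. Math.} 77 (1955).
\bibitem{Xi} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.
\end{thebibliography}

\end{document}
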